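\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\EAIP}{\mathrm{EA}_{\mathrm{IP}}}
\newcommand{\EABM}{\mathrm{EA}_{\mathrm{BM}}}
\newcommand{\Seq}{\mathrm{Seq}}
\newcommand{\SeqIP}{\mathrm{Seq}_{\mathrm{IP}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{define}{Definition}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Tight Bounds for Rounding the Ex Ante Relaxation\\ in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ex ante relaxation for selling $m$ distinct items to independent bidders. In this relaxation, each item only has to be sold at most once in expectation. We determine how much revenue is lost in rounding it, with no assumption on how a bidder's values are correlated across items. The worst-case loss is $\Theta(\sqrt{\log m})$ for submodular and XOS bidders, and $\Theta(\log m)$ for subadditive bidders. The upper bounds are attained by sequential dominant-strategy mechanisms, and hold even with private budgets. The lower bounds need no budgets, and hold against every Bayesian incentive compatible mechanism.

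We also determine the loss when both the relaxation and the mechanism must use item prices. Chawla {\em et al}~\cite{ocrs} proved an upper bound of $O(\log m)$ for subadditive bidders and a lower bound of $\Omega(\sqrt{\log m})$ for XOS bidders. We show that the loss is at most $5.83$ for submodular bidders, $\Theta(\sqrt{\log m})$ for XOS bidders, and $\Theta(\log m)$ for subadditive bidders.

Finally, we improve their $O(\log^2 m)$ approximation of the optimal buy-many revenue by item prices. We obtain the optimal $O(\log m)$ for XOS bidders, and $O(\log m\log\log m)$ for subadditive bidders.
\end{abstract}

\section{Introduction}
This paper concerns a standard method for designing auctions with many bidders. First, one asks that supply be respected only in expectation. This {\em ex ante relaxation} splits into one pricing problem per bidder, and its value is an upper bound on the optimal revenue. Then one rounds the solution by approaching the bidders one at a time. We ask how much revenue the second step must lose when bidders have combinatorial valuations.

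Bhattacharya, Conitzer, Munagala and Xia~\cite{bcmx} used the method for one divisible good and bidders with private budgets. Constant losses are also known for many items and additive bidders, possibly under publicly known constraints on what each can receive~\cite{bggm,alaei,interim}. The work on richer valuations in~\cite{cm,cz,dkl} assumes independence across items.

The obstacle to going further is that revenue is more fragile than welfare. An XOS bidder who loses each item with probability one tenth keeps nine tenths of her value. She may nevertheless switch to a much cheaper option and pay almost nothing. For arbitrary distributions over submodular, XOS or subadditive valuations, we know of no published polylogarithmic upper bound, and no superconstant lower bound, on the gap between the relaxation and the optimal auction.

The closest work restricts the single-bidder mechanisms to item pricings. Chawla, Rezvan, Teng and Tzamos~\cite{crtt} round this relaxation within a factor of $2$ for unit-demand bidders. Chawla, Christou, Dang, Huang, Kehne and Rezvan~\cite{ocrs} obtain $2$ for gross substitutes and $O(\log m)$ for subadditive bidders. They also prove a lower bound of $\Omega(\sqrt{\log m})$ for XOS bidders, and a polynomial one for general valuations. Their results leave the order of the loss undetermined for all three of the submodular, XOS and subadditive classes. As an application, they approximate the ex ante revenue of {\em buy-many} menus~\cite{ctt} within $O(\log^2 m)$, where $\Omega(\log m)$ is necessary.

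\paragraph{Our Results.} The table gives the worst-case ratio of each relaxation to the best sequential mechanism. In the second row, the XOS lower bound and the subadditive upper bound are due to~\cite{ocrs}. The lower bound in the third row is also known.

\begin{center}
\begin{tabular}{llccc}
Relaxation & Mechanism & Submodular & XOS & Subadditive\\ \hline
all menus & all menus & $\Theta(\sqrt{\log m})$ & $\Theta(\sqrt{\log m})$ & $\Theta(\log m)$\\
item prices & item prices & $\le 5.83$ & $\Theta(\sqrt{\log m})$ & $\Theta(\log m)$\\
buy-many menus & item prices & $\Theta(\log m)$ & $\Theta(\log m)$ & $O(\log m\log\log m)$
\end{tabular}
\end{center}

The first row holds with or without private budgets. It is unchanged if the mechanism may be any Bayesian incentive compatible (BIC) auction, so it gives the true gap of the relaxation. We do not know whether the factor $\log\log m$ in the last entry is needed. Our results concern revenue only, and we make no claim about running time.

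\paragraph{One-Sided Constraints and Scaling.} We build on two ideas from~\cite{bcmx}. The first is to design a mechanism against under-reporting of budgets only, and to exclude over-reporting by occasionally charging the whole amount claimed. This lets us change the price of an option without changing who can afford it. The second is to scale the relaxed solution down before rounding, so that supply is likely to be available.

A constant scaling is not enough here, and the right scaling depends on the bidder. Suppose a bidder values her option at most $L$ times its price. After scaling down by $O(L)$, a discount makes up for the items she loses. Suppose instead that she values it more than $L$ times its price. Then she will pay that price for an extra $1/L$ probability of receiving it, so one menu can separate $L$ different price levels. Only $O(\log m)$ levels matter. The two cases therefore cost $O(L)$ and $O((\log m)/L)$, and they balance at $L=\sqrt{\log m}$.

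\paragraph{Other Tools.} Replacing supply constraints by production costs follows~\cite{crtt}. Discounting a menu to steer bidders toward expensive options is a trick usually credited to Nisan; see~\cite{chk}. Yao~\cite{yao} combines it with deleting unprofitable options, as we do. Summing revenue over geometrically spaced item prices is from~\cite{bbm,ctt}. For subadditive bidders we use the prophet inequality of Correa and Cristi~\cite{cc}, and arguments from~\cite{ffgl} and~\cite{dkl}.

\paragraph{Organization of the Paper.} Section~\ref{sec:prelim} sets up the model, proves the lower bounds, and states the main theorem. Section~\ref{sec:scheme} describes the rounding scheme and the two offers it uses. Section~\ref{sec:main} proves the main theorem for XOS bidders, and Appendix~\ref{app:sub} proves it for subadditive bidders. Section~\ref{sec:item} treats item prices and buy-many menus.

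\section{Preliminaries}
\label{sec:prelim}
There are $n$ bidders and a set $M$ of $m\ge2$ items. The private type of a bidder is a monotone valuation $v$ with $v(\emptyset)=0$, together with a budget $B\in(0,\infty]$. Types are drawn independently from known distributions with finite support. A bidder's utility is her value minus her payment, or $-\infty$ if the payment exceeds $B$. She maximizes expected utility. Logarithms are to base $2$.

A valuation is {\em submodular} if marginal values decrease, {\em XOS} if it is a maximum of nonnegative additive functions, and {\em subadditive} if $v(S\cup S')\le v(S)+v(S')$. Each class contains the previous one. If $v$ is XOS and the random set $T$ misses each item with probability at most $s$, then the additive function that attains $v(S)$ shows
\begin{equation}
\label{eq:xos}
\E[v(S\cap T)]\ge(1-s)\,v(S).
\end{equation}
For a lottery $X$ over bundles, $v(X)$ is its expected value, and $X\cap T$ is the lottery obtained by intersecting its outcome with $T$.

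\paragraph{Menus.} An {\em option} is a triple $(X,p,b)$ with $0<p\le b<\infty$ or $p=b=0$. It delivers the lottery $X$ at expected price $p$, and is {\em open} to a bidder if $b\le B$. This is enforced by the randomized extraction of~\cite{bcmx}: charge $b$ with probability $p/b$, and nothing otherwise. An option that is not open then has utility $-\infty$.

A {\em menu} is a set of options that contains the null option $(\emptyset,0,0)$, and in which every type has a best open option. An {\em item pricing} $q\in[0,\infty]^M$ is the menu that sells each bundle $S$ at price $q(S)=\sum_{j\in S}q_j$; items of infinite price are withheld. An {\em offer} is a finitely supported distribution over menus. The bidder sees the menu drawn before she chooses.

A {\em sequential mechanism} visits the bidders in the order $1,\ldots,n$. It makes each bidder an offer on the unsold items, and draws her lottery at once. Bidders break ties by any fixed rule. Such a mechanism has the following properties.
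\begin{description}
\item[Incentive Compatibility (IC):] Choosing a best open option is a dominant strategy, in expectation over the coins of the mechanism.
\item[Voluntary Participation (VP):] This choice has nonnegative expected utility. In particular, no budget is ever exceeded.
\item[No Positive Transfers (NPT):] Payments are always nonnegative.
\end{description}
Let $\Seq$ be the supremum revenue of sequential mechanisms, and $\SeqIP$ that of sequential mechanisms using only item pricings. Let $\OPT$ be the supremum revenue of BIC mechanisms with nonnegative payments and nonnegative interim utilities.

\subsection{The Ex Ante Relaxation and its Gap}
\begin{define}
An {\em ex ante solution} specifies an offer for each bidder $i$, and a best open option $(X,p,b)$ for each {\em state} $\omega=(\mbox{menu},\mbox{type})$ of positive probability. If $S_i$ is the bundle that $i$ then receives, we require $\sum_i\Pr[j\in S_i]\le1$ for every item $j$. The {\em value} of the solution is the total expected payment. We write $\EA$ for the supremum value, and $\EAIP$ for the supremum when all menus are item pricings.
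\end{define}

We have $\SeqIP\le\Seq\le\OPT\le\EA$. For the last inequality, turn each report in a BIC mechanism into an option consisting of its interim lottery, its expected payment, and the essential supremum of its payment. (If that is infinite, any $b$ above $p$ and all finite budgets will do.)

We first show that the last inequality can be far from tight. In the instance, a common base value cannot be extracted, and a bonus can be extracted but is in short supply. A similar use of an outside option underlies the XOS bound of~\cite{ocrs}, which is against item pricings.

\begin{theorem}
\label{thm:lower}
There are instances with i.i.d.\ bidders and no budgets in which:
\begin{enumerate}
\item the valuations are submodular, and $\EA\ge\Omega(\sqrt{\log m})\,\OPT$;
\item the valuations are XOS, and $\EAIP\ge\Omega(\sqrt{\log m})\,\OPT$;
\item the valuations are subadditive, and $\EAIP\ge\Omega(\log m)\,\OPT$.
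\end{enumerate}
\end{theorem}
\begin{proof}
Fix $K\ge2$ and an even $g\ge4$, and put $d=g-1$. For each level $k=1,\ldots,K$, take $2^{K-k}$ disjoint copies of the complete graph on $g$ vertices. The items are the edges. A {\em star} is the set of $d$ edges at a vertex. There are $2n=g(2^K-1)$ stars and $n$ bidders. Each bidder draws a uniformly random star $\sigma$. If its level is $k$, her valuation is $2^k(h+e_\sigma)$, where in the three parts:
\begin{enumerate}
\item $h(S)=\min(|S|,d)-\one[S\mbox{ is a star}]$ and $e_\sigma(S)=\one[S=\sigma]$;
\item $h(S)=(d-1)\one[S\ne\emptyset]$ and $e_\sigma(S)=\one[S\supseteq\sigma]$;
\item $h(S)=\one[S\ne\emptyset]$ and $e_\sigma(S)=\one[S\supseteq\sigma]$.
\end{enumerate}
In part 1, $h+e_\sigma$ is the rank function of the matroid whose bases are all $d$-sets except the stars other than $\sigma$. The augmentation axiom holds because a set of size $d-1\ge2$ lies in at most one star. In part 2, $h+e_\sigma$ is the maximum of $|S\cap\sigma|$ and a unit-demand function, so it is XOS. In part 3 it takes only the values $1$ and $2$ on nonempty sets, so it is subadditive. Let $H=\max_S h(S)$.

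In part 1, offer each star of level $k$ at price $2^{k-1}$. In the other parts, price each item of level $k$ at $2^{k-1}/d$. In all cases a bidder's unique best choice is her own star. An item lies in two stars, so it is sold once in expectation. A bidder has level $k$ with probability $g2^{K-k}/(2n)$. Hence this ex ante solution has value $gK2^K/4$.

Now fix a BIC mechanism and a bidder $i$. Conditioned on her level being $k$, let $y_k$, $e_{ik}$, $P_k$ and $U_k$ be the expectations of $h$, of $e_\sigma$, of her payment and of her utility. Thus $U_k=2^k(y_k+e_{ik})-P_k$. A bidder of level $k+1$ can report a random star of level $k$, so
\[
U_{k+1}\ \ge\ 2^{k+1}y_k-P_k\ =\ 2U_k+P_k-2^{k+1}e_{ik}.
\]
Define $U_{K+1}=2^{K+1}y_K-P_K\le2^{K+1}H$, so that this also holds for $k=K$. Multiply by $2^{-k}$ and sum. Since $U_1\ge0$,
\[
\sum_k2^{-k}P_k\ \le\ 2^{-K}U_{K+1}-U_1+2\sum_ke_{ik}\ \le\ 2H+2\sum_ke_{ik}.
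\]
Any two stars of one graph intersect, so at most one bidder receives a full star of that graph. Therefore $\sum_i\frac{g2^{K-k}}{2n}e_{ik}\le2^{K-k}$, that is, $\sum_ie_{ik}\le2n/g$. It follows that
\[
\OPT\ \le\ \frac{g2^K}{2n}\Big(2Hn+\frac{4Kn}{g}\Big)\ =\ 2^K(gH+2K).
\]
The gap is thus at least $K/(4H+8K/g)$. In parts 1 and 2 we have $H<g$, and we take $g=2\lceil\sqrt K\rceil$. In part 3 we have $H=1$, and we take $g=2K$. There are at most $2K^22^K$ items, so after padding with worthless items we may take $K=\Theta(\log m)$.
\end{proof}

Our main theorem shows that these instances are the worst possible, up to constants.

\begin{theorem}[{\bf Rounding Theorem}]
\label{thm:main}
For XOS bidders with private budgets, $\EA\le O(\sqrt{\log m})\,\Seq$. For subadditive bidders with private budgets, $\EA\le O(\log m)\,\Seq$.
\end{theorem}

\section{The Rounding Scheme: Arbitrary Menus}
\label{sec:scheme}
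Fix an ex ante solution of value $R>0$. Throughout the paper we put
\begin{equation}
\label{eq:par}
\tau=4m^2R,\qquad \Lambda=\lceil\log(256m^3)\rceil,\qquad \beta=2^{-\Lambda}\tau,\qquad\mbox{so that}\quad\beta m\le R/64 .
\end{equation}
When discussing one bidder we drop her index. We write $(v,B)$ for her type and $(X,p,b)$ for her option in the state $\omega$, and $S$ for the outcome of $X$.

\subsection{Auction}
The scheme takes a scale $s\in(0,1]$ and, for each bidder $i$ and set $T$, an offer $O_i(T)$ that uses only items of $T$.
\begin{center}
\framebox{\begin{minipage}{5.3in}
{\sc Scale and Offer}

\smallskip
Set $T_1=M$. For $i=1,\ldots,n$:
\begin{enumerate}
\item With probability $s$ make the offer $O_i(T_i)$ to bidder $i$. Otherwise skip her.
\item Obtain $T_{i+1}$ from $T_i$ by removing the items she receives.
\end{enumerate}
\end{minipage}}
\end{center}
We use $s=1$ unless stated otherwise. The set $T_i$ depends only on earlier bidders and on the seller's coins. It is therefore independent of $(\omega_i,S_i)$, which is what allows us to apply (\ref{eq:xos}).

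\subsection{Properties}
A bidder facing a modified menu may buy items she did not buy before. We control this by duality. A {\em resource} is a family of nonempty bundles. We use two kinds: an item $j$, identified with the bundles containing it, and a single bundle. Given costs $c_r\ge0$ for the resources, put $c(A)=\sum_{r\ni A}c_r$. The {\em profit} of an option is its price minus the expected cost of its bundle.

\begin{lemma}
\label{lem:dual}
Fix a bidder and bounds $x_r\ge0$ on the resources. Call an offer {\em admissible} if none of its options uses a resource with $x_r=0$. Suppose that for every $c\ge0$, some admissible offer has expected profit at least $\rho-c\cdot x$. Then for every $\epsilon>0$, some admissible offer has revenue at least $\rho-\epsilon$ and uses each resource $r$ with probability at most $x_r$. The same holds within the class of item pricings.
\end{lemma}
\begin{proof}
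The pairs (usage vector, revenue) of admissible offers form a bounded convex set, since offers can be mixed. The offer that sells nothing strictly satisfies every constraint with $x_r>0$. By Lagrangian duality under Slater's condition, the supremum revenue subject to the constraints is $\inf_{c\ge0}\sup(\mbox{profit}+c\cdot x)\ge\rho$.
\end{proof}

We omit $\epsilon$ from now on. This is harmless because $\Seq$ and $\SeqIP$ are suprema. Our first offer is a discounted copy of the original one. Put $\ell_T=v(X)-v(X\cap T)$.

\begin{lemma}[Discount Lemma]
\label{lem:discount}
For every set $G$ of states and every $T\subseteq M$, some offer on $T$ has revenue at least $\E[\one_G(p/4-\ell_T/2)]$ and sells each item $j$ with probability at most $x_j=\Pr[\omega\in G,\ j\in S\cap T]$.
\end{lemma}
\begin{proof}
Remove the items with $x_j=0$ from $T$. This does not change $X\cap T$ for states in $G$. Make the menus of the solution finite by deleting the non-null options that no state picks.

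Fix item costs $c$. In each menu, delete every option $(X',p',b')$ with $c(X'\cap T)>p'/4$, and replace each remaining one by $(X'\cap T,p'/2,b')$. The profit of this new option is at least $p'/4\ge0$.

Consider a state whose own option survives, and suppose the bidder now picks the copy of $(X',p',b')$. Then
\[
v(X'\cap T)-p'/2\ \ge\ v(X\cap T)-p/2 .
\]
Since $b'$ is unchanged, the original option was also open to her. Hence
\[
v(X'\cap T)-p'\ \le\ v(X')-p'\ \le\ v(X)-p .
\]
Subtracting gives $p'/2\ge p/2-\ell_T$, so the profit is at least $p/4-\ell_T/2$. If her own option was deleted, then $p/4-c(X\cap T)<0$. So in every state the profit is at least $\one_G(p/4-\ell_T/2-c(X\cap T))$. Now apply Lemma~\ref{lem:dual}.
\end{proof}

The second offer ignores the original prices. It suits bidders whose value is much larger than the amount we hope to collect. Let $\pi(Y)$ be the probability that the lottery $Y$ is nonempty, and $Y(A)$ the probability that it equals $A$.

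\begin{lemma}[Ladder Lemma]
\label{lem:ladder}
Let $1\le L\le\Lambda$ be an integer, and put $\kappa=L/(3\Lambda)$. Suppose each state has a target lottery $Y$ and a number $z$ with
\[
0\le z\le\min(B,\tau)\qquad\mbox{and}\qquad v(Y)\ge2Lz .
\]
Then some offer has revenue at least $\frac\kappa4\E[z-\beta\pi(Y)]$, uses only bundles that occur in the targets, and sells each nonempty bundle $A$ with probability at most $\kappa\E[Y(A)]$.
\end{lemma}
\begin{proof}
The resources are the nonempty bundles. Fix their costs $c$. Call the numbers $\beta,2\beta,\ldots,2^{\Lambda-1}\beta=\tau/2$ {\em rungs}. Split them into $\lceil\Lambda/L\rceil$ blocks of at most $L$ consecutive rungs. We use the following menus, in which all prices are charged deterministically.
\begin{itemize}
\item Each block has a {\em ladder menu}. Let $a$ be the $r$-th smallest rung of the block, and let $Y'$ be any target with $c(Y')\le a/2$. At price $a$, the menu delivers $Y'$ with probability $r/L$, and nothing otherwise.
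\item The {\em linear menu} sells every lottery $Y'$ over $\emptyset$ and the bundles occurring in the targets, at price $2c(Y')+\beta\pi(Y')$.
\end{itemize}
The profit of every option is at least half its price. We claim that in each state, one of these menus has profit at least
\begin{equation}
\label{eq:goal}
(z-\beta\pi(Y))/4-c(Y).
\end{equation}
We may assume this quantity is positive.

\paragraph{Case 1. $z\ge\beta$:} Let $a$ be the largest rung that is at most $z$, and let it be the $r$-th of its block. Then $z/2\le a\le B$ and $c(Y)\le z/4\le a/2$. Let $V$ be the bidder's largest value for a target of cost at most $a/2$. Thus $V\ge v(Y)\ge2La$. At rung $a$ she can get utility $rV/L-a$. Lower rungs offer only targets that are also offered at $a$. So they, and the null option, give her at most $(r-1)V/L\le rV/L-2a$. She therefore pays at least $a$, and the profit is at least $a/2\ge z/4$.

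\paragraph{Case 2. $z<\beta$:} Since (\ref{eq:goal}) is positive, $v(Y)\ge z>2c(Y)+\beta\pi(Y)$. So some nonempty bundle $A$ occurring in $Y$ has $v(A)>2c(A)+\beta$. In the linear menu, her best lottery either exhausts her budget or is never empty, for otherwise she would move some probability from $\emptyset$ to $A$. She therefore pays at least $\min(B,\beta)\ge z$, and the profit is at least $z/2$.

\medskip
This proves the claim. There are at most $\Lambda/L+2\le1/\kappa$ menus, and all profits are nonnegative. A uniformly random menu thus has profit at least $\kappa$ times (\ref{eq:goal}) in every state. Now apply Lemma~\ref{lem:dual}.
\end{proof}

Finally, sufficiently rare events can be served with no contention at all.

\begin{lemma}
\label{lem:rare}
Suppose $\sum_i\eta_i\le1/(2m)$, and each bidder $i$ has an offer on $M$ with revenue at least $\rho_i\ge0$ that sells each item with probability at most $\eta_i$. Making these offers for as long as nothing has been sold earns at least $\frac12\sum_i\rho_i$.
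\end{lemma}
\begin{proof}
By the union bound, the probability that anything is sold is at most $m\sum_i\eta_i\le1/2$. So each offer is made with probability at least $1/2$, independently of the bidder's type.
\end{proof}

\section{The Rounding Theorem}
\label{sec:main}
We now prove Theorem~\ref{thm:main} for XOS bidders.

\subsection{Notation}
Put $L=\lceil\sqrt\Lambda\rceil$. A state is {\em expensive} if $p>\tau$, and {\em cheap} if $0<p\le\tau$. A cheap state is {\em tight} if $v(X)<2Lp$, and {\em slack} otherwise. Split the value of the solution accordingly:
\[
R=R_{\rm exp}+R_{\rm cheap}=R_{\rm exp}+R_{\rm tight}+R_{\rm slack}.
\]

\subsection{Proof for XOS Bidders}
\begin{claim}
\label{cl:exp}
For any monotone valuations, $R_{\rm exp}\le8\,\Seq$.
\end{claim}
\begin{proof}
Let $\eta_i$ be the probability that the state of $i$ is expensive. By Markov's inequality, $\sum_i\eta_i\le R/\tau\le1/(2m)$. Apply Lemma~\ref{lem:discount} to the expensive states with $T=M$, and then Lemma~\ref{lem:rare}.
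\end{proof}

\begin{claim}
$R_{\rm tight}\le64L\,\Seq$.
\end{claim}
\begin{proof}
Run {\sc Scale and Offer} with $s=1/(8L)$, using the offers of Lemma~\ref{lem:discount} for the tight states. Item $j$ is sold with probability at most $s\sum_i\Pr[j\in S_i]\le s$. By (\ref{eq:xos}), in a tight state the expectation of $\ell_{T_i}$ is at most $sv(X)\le p/4$. The revenue is therefore at least $s(\frac14-\frac18)R_{\rm tight}$.
\end{proof}

\begin{claim}
$R_{\rm slack}\le18(\Lambda/L)\,\Seq+3R/128$.
\end{claim}
\begin{proof}
Given $T$, assign to each slack state the target $Y=X\cap T$ and the number $z=p\,v(Y)/v(X)$. Assign $Y=\emptyset$ and $z=0$ to the other states. In a slack state $z\le p\le\min(B,\tau)$ and $v(Y)\ge2Lz$, so Lemma~\ref{lem:ladder} applies. Run {\sc Scale and Offer} with its offers.

Each item is sold with probability at most $\kappa\le1/3$. By (\ref{eq:xos}), the expected sum of the numbers $z$ is at least $\frac23R_{\rm slack}$. The expected sum of the numbers $\pi(Y)$ is at most $\sum_i\E|S_i|\le m$. By (\ref{eq:par}),
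\[
\Seq\ \ge\ \frac{L}{12\Lambda}\Big(\frac23R_{\rm slack}-\frac R{64}\Big). \qedhere
\]
\end{proof}

Adding the three claims gives $\frac{125}{128}R\le(8+64L+18\Lambda/L)\,\Seq=O(\sqrt{\log m})\,\Seq$. This proves the XOS case. For subadditive bidders (\ref{eq:xos}) fails, and we must control the whole distribution of the unsold set. The Ladder Lemma allows this, because it bounds the probability of each bundle. Appendix~\ref{app:sub} gives the proof.

\section{Item Prices and Buy-Many Menus}
\label{sec:item}
In this section bidders have no budgets, and the seller may post only item prices. All resources are items. Whenever we apply Lemma~\ref{lem:dual}, the items with $x_j=0$ are withheld. The bundles against which we compare the bidder's choice will never contain such items.

\paragraph{Problem Statement.} A menu is {\em buy-many}~\cite{ctt} if no bidder can beat its best option by adaptively buying several options and keeping the union of the outcomes. Let $\EABM$ be the supremum value of ex ante solutions with buy-many menus. We compare $\EAIP$ and $\EABM$ with $\SeqIP$.

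\subsection{Submodular Bidders}
Part 1 of Theorem~\ref{thm:lower} used bundle prices. With item prices the loss is only a constant.

\begin{theorem}
For submodular bidders, $\EAIP\le(3+2\sqrt2)\,\SeqIP\le5.83\,\SeqIP$.
\end{theorem}
\begin{proof}
Let $\theta=\sqrt2-1$. Suppose a bidder demands $S$ at prices $q$, and demands $A$ when the items of $T$ are offered at prices $\theta q+c$. Let $S'\subseteq S\cap T$, and put $C=(S\setminus S')\cup A$. By monotonicity, submodularity and the optimality of $A$, in this order,
\[
v(S)-v(C)\ \le\ v(C\cup S')-v(C)\ \le\ v(A\cup S')-v(A)\ \le\ \theta q(S')+c(S').
\]
By the optimality of $S$, we have $v(S)-v(C)\ge q(S)-q(C)\ge q(S')-q(A)$. Hence the profit satisfies
\begin{equation}
\label{eq:submod}
\theta q(A)\ \ge\ \theta(1-\theta)q(S')-\theta c(S').
\end{equation}

We now equalize selection probabilities as in~\cite{alaei}. Put $\gamma=1/(1+\theta)$, and assume inductively that $\Pr[j\in T_i]\ge\gamma$ for all $j$. Let $S'_i$ keep each $j\in S_i\cap T_i$ with probability $\gamma/\Pr[j\in T_i]$. Condition on $T_i$. By (\ref{eq:submod}) and Lemma~\ref{lem:dual}, there is an offer with revenue at least $\theta(1-\theta)\E[q(S'_i)\mid T_i]$ that sells $j$ with probability at most $\theta\Pr[j\in S'_i\mid T_i]$. Make this offer.

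Averaging over $T_i$, bidder $i$ buys $j$ with probability at most $\theta\gamma\Pr[j\in S_i]$. So $\Pr[j\in T_{i+1}]\ge1-\theta\gamma=\gamma$, which continues the induction. Her expected payment is at least $\theta(1-\theta)\gamma\,\E[q(S_i)]$, and $\theta(1-\theta)\gamma=3-2\sqrt2$.
\end{proof}

\subsection{XOS and Subadditive Bidders}
\begin{theorem}
\label{thm:item}
For XOS bidders, $\EAIP\le O(\sqrt{\log m})\,\SeqIP$ and $\EABM\le O(\log m)\,\SeqIP$. For subadditive bidders, $\EABM\le O(\log m\log\log m)\,\SeqIP$.
\end{theorem}

The factor $\log m$ is needed already for one submodular bidder. In the standard example $v(S)=\sum_{k\le|S|}1/k$, selling only the grand bundle is buy-many and earns $v(M)$. If the bidder buys $k$ items at item prices, each costs at most $1/k$, so the revenue is at most $1$.

For the proof, write $D=\SeqIP$, and fix an ex ante solution of value $R$ in the relevant class. We may assume $D\le R$. Call a bidder {\em large} if $v(M)>\tau$, and {\em small} otherwise. Split $R=R_{\rm large}+R_{\rm small}$ accordingly.

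\begin{claim}
\label{cl:large}
$\sum_i\Pr[i\mbox{ is large}]\le1/(2m)$.
\end{claim}
\begin{proof}
Price every item at $\tau/m$. By subadditivity, a large bidder values some item above this price. So something is sold whenever some bidder is large, and that event has probability at most $mD/\tau\le1/(4m)$. By independence, the sum is at most $-\ln(1-\frac1{4m})\le\frac1{2m}$.
\end{proof}

Let $w_i=v_i$ if $i$ is small, and $w_i=0$ otherwise. Random bundles $Y_i$, each jointly distributed with $v_i$, are {\em $\delta$-feasible} if $\sum_i\Pr[j\in Y_i]\le\delta$ for all $j$. Let $f(\delta)$ be the maximum of $\sum_i\E[w_i(Y_i)]$ over $\delta$-feasible bundles.

\begin{lemma}
\label{lem:welfare}
For XOS bidders, $f(1)\le2\Lambda D+R/16$. For subadditive bidders, $f(1)\le2\lceil\log\Lambda\rceil\Lambda D+R/16$.
\end{lemma}
\begin{proof}
Let the $Y_i$ be $\delta$-feasible. Fix a bidder, a set $T$ and costs $c$, and put $x_j=\Pr[j\in Y\cap T]/\Lambda$. Let $U(a)$ be her utility when each item $j$ with $x_j>0$ costs $c_j+a$, and let $A$ be her demand. She could still buy $A$ if $a$ were doubled, so the profit $a|A|$ is at least $U(a)-U(2a)$.

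Choose $a$ uniformly from $\beta,2\beta,\ldots,\tau/2$. A small bidder has $U(\tau)=0$, so her expected profit is at least $U(\beta)/\Lambda$. Also $U(\beta)\ge v(Y\cap T)-\beta|Y|-c(Y\cap T)$. The profit from a large bidder is nonnegative. By Lemma~\ref{lem:dual}, some offer respects the bounds $x$ and earns at least $\E[w(Y\cap T)-\beta|Y|]/\Lambda$. Running {\sc Scale and Offer} with these offers gives
\begin{equation}
\label{eq:star}
\sum_i\E[w_i(Y_i\cap T_i)]\le\Lambda D+\delta R/64,\qquad\mbox{where}\quad\Pr[j\notin T_i]\le\delta/\Lambda .
\end{equation}
Here $T_i$ is independent of $(v_i,Y_i)$. For XOS bidders, take optimal bundles for $\delta=1$ and apply (\ref{eq:xos}).

For subadditive bidders we use the squaring argument of~\cite{dkl}. The bundles $Y_i\setminus T_i$ are $\delta^2$-feasible, and $w_i(Y_i)\le w_i(Y_i\cap T_i)+w_i(Y_i\setminus T_i)$. So (\ref{eq:star}) gives $f(\delta)-f(\delta^2)\le\Lambda D+\delta R/64$. Sum this over $\delta=2^{-2^k}$ for $0\le k<\lceil\log\Lambda\rceil$. These values add up to less than $1$, so
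\[
f(1/2)\ \le\ \lceil\log\Lambda\rceil\Lambda D+R/64+f(2^{-\Lambda}).
\]
Since $w_i(Y_i)\le\tau|Y_i|$, we have $f(2^{-\Lambda})\le2^{-\Lambda}\tau m\le R/64$. Finally $f(1)\le2f(1/2)$, by emptying each bundle with probability $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:item}]
First let the solution consist of item pricings, and let the bidders be XOS. Suppose a bidder demands $S$ at prices $q$, and demands $A$ when $T$ is offered at prices $q/2+c$. Then
\[
v(A)-q(A)/2\ \ge\ v(S\cap T)-q(S)/2-c(S\cap T)\qquad\mbox{and}\qquad v(A)-q(A)\le v(S)-q(S).
\]
So the profit $q(A)/2$ is at least $p/2-\ell_T-c(S\cap T)$, and it is also nonnegative. By Lemma~\ref{lem:dual}, for any set $G$ of states, some offer earns at least $\E[\one_G(p/2-\ell_T)]$ and sells $j$ with probability at most $\Pr[\omega\in G,\ j\in S\cap T]$.

Take $G$ to be the large states and $T=M$. Claim~\ref{cl:large} and Lemma~\ref{lem:rare} give $R_{\rm large}\le4D$. Next take $G$ to be the small states, and run {\sc Scale and Offer} with $s=1/\sqrt\Lambda$. By (\ref{eq:xos}), $D\ge s(R_{\rm small}/2-sf(1))$. With Lemma~\ref{lem:welfare},
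\[
R\ \le\ 4D+2D/s+2sf(1)\ \le\ (4+6\sqrt\Lambda)D+R/8 .
\]
This proves the first bound.

Now let the solution consist of buy-many menus. Since $p\le v(X)$, we have $R_{\rm small}\le f(1)$. For large bidders we follow~\cite{ctt,crtt}. Given a menu, let $q_j$ be the infimum of $p'/\Pr[j\in X']$ over its options that can deliver $j$, or $\infty$ if there is none. Then the chosen option has $\E[q(S)]\le mp$. By repeating options until the desired items appear, the bidder can obtain a superset of any bundle $A$ at expected cost at most $q(A)+\epsilon$. Hence $v(A)-q(A)\le v(X)-p$ for all $A$.

Put $J=\lceil\log2m\rceil$ and $x_j=\Pr[\mbox{large},\ j\in S]/J$. Let $U(\theta)$ be the utility at prices $\theta q+c$. As before, the profit at these prices is at least $U(\theta)-U(2\theta)$. For a large bidder,
\[
U(2^{-J})-U(1)\ \ge\ \big(v(X)-p/2-c(X)\big)-\big(v(X)-p\big)\ =\ p/2-c(X).
\]
Choose $\theta$ uniformly from $2^{-1},\ldots,2^{-J}$. By Lemma~\ref{lem:dual}, some offer respects $x$ and earns at least $\E[p\,\one_{\rm large}]/(2J)$. Claim~\ref{cl:large} and Lemma~\ref{lem:rare} give $R_{\rm large}\le4JD$. So $R\le4JD+f(1)$, and Lemma~\ref{lem:welfare} gives the other two bounds.
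\end{proof}

For completeness, we note that the bound $\EAIP\le O(\log m)\,\SeqIP$ of~\cite{ocrs} for subadditive bidders also follows. As observed there, a demanded set satisfies $v(S\cap T)\ge v(S)-v(S\setminus T)\ge q(S\cap T)$. So (\ref{eq:star}) with $Y_i=S_i$ gives $R_{\rm small}/2\le\Lambda D+R/64$. The bound $R_{\rm large}\le4D$ used only subadditivity.

\appendix
\section{Proof of the Rounding Theorem: Subadditive Bidders}
\label{app:sub}
By Claim~\ref{cl:exp}, it remains to bound $R_{\rm cheap}$. We find an online allocation rule with large welfare, and then make the seller's unsold set follow that rule in distribution.

\subsection{Two Facts about Welfare}
\begin{theorem}[Correa and Cristi~\cite{cc}]
\label{thm:cc}
Suppose independent monotone subadditive valuations with known distributions are revealed in a fixed order. For every $\epsilon>0$ there is an online algorithm, irrevocably giving each arrival a bundle of the remaining items, whose expected welfare is at least $1/(6+\epsilon)$ times the expected maximum welfare.
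\end{theorem}

The second fact follows from the analysis of first-price auctions by Feldman {\em et al}~\cite{ffgl}. We include the argument because we need it against an ex ante benchmark.

\begin{lemma}
\label{lem:ffgl}
Let the pairs $(w_i,S_i)$ be independent with finite support. Suppose each $w_i$ is monotone and subadditive, and $\sum_i\Pr[j\in S_i]\le1$ for all $j$. Then the expected maximum welfare is at least $\frac12\sum_i\E[w_i(S_i)]$.
\end{lemma}
\begin{proof}
Sell the items by simultaneous first-price auctions with bids in $\{0,\epsilon,2\epsilon,\ldots,H\}$, where $H$ exceeds every value. Break ties by index. This finite Bayesian game, with types $(w_i,S_i)$, has a mixed equilibrium. In it no item sells at price $H$, since the winner would gain by bidding $0$ on that item instead. So nobody bids $H$.

Fix $i$ and her type. Let $t$ be the vector of highest bids of the others, and let $t'$ be an independent copy. If she bids $t'_j+\epsilon$ on each $j\in S_i$ and $0$ elsewhere, she wins at least $\{j\in S_i:t'_j\ge t_j\}$. This set has the same distribution as $\{j\in S_i:t_j\ge t'_j\}$, and the two together cover $S_i$. By subadditivity, her equilibrium utility is at least $w_i(S_i)/2-\sum_{j\in S_i}(\bar t_j+\epsilon)$, where $\bar t_j\ge\E[t_j]$ is the expected price of $j$.

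Take expectations and sum over $i$. The total utility is at least $\frac12\sum_i\E[w_i(S_i)]-\sum_j\bar t_j-m\epsilon$. Welfare is total utility plus $\sum_j\bar t_j$. Now let $\epsilon\to0$.
\end{proof}

\subsection{Following the Online Rule}
Given the state of bidder $i$ and the outcome $S_i$ of her lottery $X$, define
\[
w_i(A)=\frac{p}{v(X)}\,v(A\cap S_i)
\]
if the state is cheap, and $w_i=0$ otherwise. In a cheap state $v(X)\ge p>0$, so this is well defined. The $w_i$ are independent, monotone and subadditive, and $\sum_i\E[w_i(S_i)]=R_{\rm cheap}$.

By Lemma~\ref{lem:ffgl} and Theorem~\ref{thm:cc}, the best online algorithm for these valuations has expected welfare at least $R_{\rm cheap}/14$. By backward induction, we may take its bundle $A_i$ to be a function of the remaining set $T$, the state $\omega_i$ and the outcome $S_i$. We may also take $A_i\subseteq S_i\cap T$, since leaving more items never hurts.

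Fix $i$ and $T$. For each state, let $Y$ be the distribution of $A_i$ when $S_i$ is drawn from $X$, and let $z=\frac12\E[w_i(A_i)\mid\omega_i]$. In a cheap state $z=p\,v(Y)/(2v(X))$. Since $v(Y)\le v(X)$, we have $z\le p\le\min(B,\tau)$. Since $p\le v(X)$, we have $v(Y)\ge2z$. In the other states $z=0$. So Lemma~\ref{lem:ladder} applies with $L=1$. Its offer sells each nonempty bundle $A$ with probability at most $\Pr[A_i=A\mid T]$.

The seller makes this offer. If the bidder receives nothing, the seller withdraws a random bundle from sale for good. Its distribution is chosen so that the bundle removed in this step, whether sold or withdrawn, equals each $A$ with probability exactly $\Pr[A_i=A\mid T]$. The bound on the sale probabilities makes this possible.

By induction, the set still on sale before each bidder has the same distribution as the remaining set of the online algorithm. Hence the expected sum of the numbers $z$ is at least $R_{\rm cheap}/28$, and that of the numbers $\pi(Y)$ is at most $m$. By Lemma~\ref{lem:ladder} and (\ref{eq:par}),
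\[
\Seq\ \ge\ \frac1{12\Lambda}\Big(\frac{R_{\rm cheap}}{28}-\frac R{64}\Big).
\]
With Claim~\ref{cl:exp}, this gives $R\le(8+336\Lambda)\,\Seq+\frac7{16}R$. So $R\le O(\log m)\,\Seq$, which completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
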